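\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\GL}{GL}
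\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\gnu}{gnu}
\DeclareMathOperator{\codim}{codim}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The number of groups of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number $\gnu(n)$ of groups of order $n$ can be as large as $\exp(\Theta((\log n)^3))$. We give an exact formula for $\gnu(n)$ that holds for every $n$ and can be evaluated in deterministic time $\exp(O((\log n)^{5/2}))$. For $n=p^m$ the time is $p^{O(m^{5/2})}$, whereas there are $p^{2m^3/27+O(m^2)}$ groups to be counted. The formula rests on a structure theorem: every group of order $n$ has a characteristic subgroup $B$ of index $\exp(O(\sqrt{\log n}))$ such that $B'=H'$ for some subgroup $H\leq B$ with $O(\sqrt{\log n})$ generators. We deduce that all groups of order $n$ arise from only $\exp(O((\log n)^{5/2}))$ extension problems, and we show that the exponent $5/2$ in this statement is best possible. Within the same time bound, one can count the groups of order $n$ that satisfy a fixed law, and generate an isomorphism type of order $n$ uniformly at random.
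\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\noindent Let $\gnu(n)$ be the number of groups of order $n$, up to isomorphism. The growth of this function is well understood, see Blackburn et al.\ \cite{BNV}. Higman \cite{Hig1} and Sims \cite{Sims} proved that $\log_p\gnu(p^m)\sim 2m^3/27$, and Pyber \cite{Pyber} obtained a matching upper bound for general orders. Recently, Su-Xia \cite{SuXia} and Li-Qiao \cite{LiQiao} showed that
\begin{equation}\label{eq_HS}
\gnu(p^m)=p^{\frac{2}{27}m^3-\frac49m^2+O(m)},
\end{equation}
and \cite{SuXia} determines $\gnu(p^m)$ for fixed $p$ with a relative error that tends to $0$.

Much less is known about exact values. H\"older \cite{Holder} found a formula for squarefree $n$ in 1895, and Dietrich-Jefferies \cite{DJ} have now extended it to cubefree $n$. These orders admit few groups: it is shown in \cite{DJ} that there are at most $n^{2+o(1)}$. For the orders that admit many groups, the known values come from large classifications. The number $\gnu(2^{10})$ is known \cite{BEO,Burrell}, but $\gnu(2^{11})$ is not. Methods of Higman \cite{Hig2} and Eick-O'Brien \cite{EO} count the $p$-groups with central elementary abelian Frattini subgroup without listing them. However, direct products with $C_{p^3}$ show that $p^{2m^3/27-O(m^2)}$ groups of order $p^m$ lie outside this class, and we know of no earlier method that computes $\gnu(p^m)$ in time $p^{o(m^3)}$.

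Wilf \cite{Wilf} proposed to regard a formula as an answer to an enumeration problem if evaluating it costs a vanishing fraction of listing the objects. Our main result gives such an answer for finite groups. In all our theorems, $n>1$ is an arbitrary integer, $p$ is its smallest prime divisor, and $m=\lceil\log_pn\rceil$; all implied constants are absolute.

\begin{thmA}
There is a deterministic algorithm that computes $\gnu(n)$ in time $p^{O(m^{5/2})}$, and hence in time $\exp(O((\log n)^{5/2}))$.
\end{thmA}

For $n=p^m$ with $m\geq2$, the running time is $\gnu(n)^{O(1/\sqrt m)}$, uniformly in $p$. Similarly, if there are $N$ groups of order at most $x$, then $N$ can be computed in time $N^{o(1)}$.

The reason behind Theorem A is that most of the classification problem is linear. We call a triple $(Q,N,\chi)$ of finite groups $Q$ and $N$ and a homomorphism $\chi\colon Q\to\Out(N)$ a \emph{frame}; this is an abstract kernel in the sense of Eilenberg-Mac Lane \cite{EM}. A group $G$ \emph{arises from} this frame if there is an extension $1\to N\to G\to Q\to1$ that induces $\chi$. The extensions with a given frame are the solutions of a system of linear equations over $Z(N)$. We show that very few frames are needed, and we determine the exact exponent.

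\begin{thmB}
There is a set of $p^{O(m^{5/2})}$ frames from which all groups of order $n$ arise. If $n=p^m$, then every such set has at least $p^{m^{5/2}/72-O(m^2)}$ members.
\end{thmB}

The upper bound relies on the following property of arbitrary finite groups, where a prime denotes the derived subgroup.

\begin{thmC}
Every group $G$ of order $n$ has a characteristic subgroup $B$ of index at most $p^{2\lceil\sqrt m\,\rceil}$ and a subgroup $H\leq B$ with $O(\sqrt m)$ generators such that $H'=B'$.
\end{thmC}

The idea of describing a $p$-group $G$ by means of a subgroup $H$ with $H'=G'$ is due to Sims \cite{Sims}. The least number of generators of such an $H$ is called the Sims rank of $G$; it is a central parameter in \cite[Chapter 5]{BNV} and \cite{LiQiao}, and it can be linear in $m$. Theorem~C says that it drops to $O(\sqrt m)$ in a subgroup of small index, and that this holds without any nilpotency or solvability assumption. The square roots cannot both be improved, see Remark \ref{rem_sharp}.

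\subsection{The counting formula}\label{sec_introformula}
Theorem A is obtained by evaluating the following expression.

\begin{thmD}
The number of isomorphism types of groups of order $n$ is
\[\gnu(n)=\sum_{F\in\cF(n)}\ \frac{1}{|\Aut(F)|}\sum_{\theta\in\Aut(F)}\ \sum_{x\in\cP(F)}\mu(x)\,\big|\cE(F)_x^\theta\big|.\]
This sum has $p^{O(m^{5/2})}$ terms, and all of them can be computed in time $p^{O(m^{5/2})}$.
\end{thmD}

The notation is introduced in Sections \ref{sec_frames} and \ref{sec_formula}; its meaning is as follows.
\begin{itemize}
\item We attach to each group $G$ a characteristic subgroup $D(G)$, the intersection of the derived subgroups of all normal subgroups of small index. We call $G$ \emph{reduced} if $D(G)=1$. The set $\cF(n)$ contains the frames defined by $D(G)\unlhd G$ for all $G$ of order $n$. It is constructed without running through these groups.
\item For $F=(Q,N,\chi)$, the set $\cE(F)$ consists of the equivalence classes of extensions with frame $F$. The average over $\Aut(F)$ counts orbits on this set with the Cauchy-Frobenius Lemma, as in \cite{Hig2,EO,DJ}.
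\item The innermost sum is a M\"obius inversion over the poset $\cP(F)$ of reduced quotients that such an extension might have. It removes the extensions $E$ with $D(E)\neq N$, so that each group is counted for exactly one frame.
\item The set $\cE(F)_x^\theta$ consists of the classes that are fixed by $\theta$ and have the quotient $x$. It is empty or a coset of a subgroup of $H^2(Q,Z(N))$, so its size is found by linear algebra.
\end{itemize}

Our formula is not combinatorial in the strict sense of \cite{DJ}, since it uses auxiliary groups. Its advantage is asymptotic and concerns the orders that admit many groups; for cubefree orders the formula in \cite{DJ} is far more efficient. We have not optimised the constants, and we claim no new numerical values. The proofs depend on the classification of the finite simple groups through Theorem \ref{thm_cited} and Lemma \ref{lem_list}.

\smallskip

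{\bf Structure of this paper.} Section \ref{sec_prelim} fixes notation and states the results we quote. Theorem C is proved in Section \ref{sec_struct}, Theorem B in Section \ref{sec_frames}, and Theorems A and D in Section \ref{sec_formula}. Section \ref{sec_app} treats subclasses, random generation, and identification.

\section{Preliminary results}\label{sec_prelim}

\noindent All groups are finite, and $q$ denotes a prime. We write $d(G)$ for the least number of generators of $G$, and $\lambda(x)$ for the number of prime factors of $x$, counted with multiplicity. If $M$ is an irreducible $\GF(q)G$-module, then $\delta_G(M)$ is the number of factors in a chief series of $G$ that are $G$-isomorphic to $M$. If $\beta$ is a bilinear map, then $\beta(X,Y)$ is the span of all $\beta(x,y)$ with $x\in X$ and $y\in Y$.

\begin{notation}\label{not_setup}
Throughout, $n>1$ is an integer with smallest prime divisor $p$, and
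\[m=\lceil\log_pn\rceil,\qquad k=\lceil\sqrt m\,\rceil,\qquad t=p^{2k}.\]
Thus $n\leq p^m\leq n^2$ and $m\leq k^2\leq4m$. Every divisor $x$ of $n$ satisfies $\lambda(x)\leq m$, and $\lambda(x)\leq2k$ if $x\leq t$. A quantity is \emph{moderate} if it is at most $n^{O(km)}$, that is, at most $p^{O(m^{5/2})}$.
\end{notation}

Our algorithms store groups as multiplication tables. A group $X$ of order dividing $n$ satisfies $d(X)\leq\lambda(|X|)\leq m$. It has at most $n^m$ subgroups, and at most $|Y|^{d(X)}$ homomorphisms into a group $Y$. For groups of order dividing $n$, exhaustive search therefore finds all subgroups, homomorphisms, and isomorphisms in time $n^{O(m)}$. In particular, duplicates can be removed from a list of moderate length in moderate time. Linear systems over finite abelian groups can be solved in polynomial time \cite{KB}, so $H^2(Q,M)$ can be computed in time $n^{O(1)}$ if $|Q|,|M|\leq n$. We use these facts without further comment.

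\subsection{Quoted results}
Parts a) and b) of the next theorem are due to Lubotzky \cite{Lub1} and Kov\'acs-Robinson \cite{KR}, respectively. Part c) is a result of Pyber, see \cite{Lub2} and \cite{LPS}.

\begin{theorem}\label{thm_cited}
There is an absolute constant $c\in\mathbb{N}$ such that the following hold.
\begin{itemize}
\item[\rm a)] For $d\geq1$, there are at most $x^{cd\lambda(x)}$ isomorphism types of groups $G$ with $|G|=x$ and $d(G)\leq d$.
\item[\rm b)] Every completely reducible subgroup $G\leq\GL_e(q)$ satisfies $d(G)\leq3e/2$.
\item[\rm c)] Every finite group has at most $i^c$ core-free maximal subgroups of index $i$.
\end{itemize}
\end{theorem}

The slice rank of a trilinear form is bounded linearly in terms of its analytic rank, by work of Adiprasito et al.\ \cite{AKZ} and Cohen-Moshkovitz \cite{CM}. We need the following consequence.

\begin{lemma}\label{lem_slice}
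Let $\gamma\colon V\times V\to Y$ be a bilinear map of finite $\GF(q)$-spaces, and let $a\geq1$. If $\gamma(x,y)=0$ for at least $q^{-a}|V|^2$ pairs $(x,y)$, then there is $V_1\leq V$ with $\codim V_1\leq38a$ and $\dim\gamma(V_1,V_1)\leq38a$.
\end{lemma}
\begin{proof}
By Lampert \cite[Theorem 1.2]{Lampert}, the associated trilinear form on $V\times V\times Y^*$ is a sum of at most $5a+4\log_q(a+1)+29\leq38a$ terms, each the product of a linear form in one variable and a bilinear form in the other two. Let $V_1$ be the common kernel of those linear forms that are defined on a copy of $V$. The remaining linear forms are elements of $Y$, and their span contains $\gamma(V_1,V_1)$.
\end{proof}

\subsection{Groups with few generators}
Let $\cX$ be a set of representatives of the groups whose order divides $n$ and is at most $t$.

\begin{lemma}\label{lem_list}
The following hold.
\begin{itemize}
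\item[\rm a)] For $d\geq1$, the groups $E$ of order dividing $n$ with $d(E)\leq d$ can be listed in time $n^{O(dm)}$.
\item[\rm b)] The set $\cX$ has $p^{O(km)}$ members and can be computed in moderate time. A group of order dividing $n$ has $p^{O(km)}$ normal subgroups of index at most $t$.
\end{itemize}
\end{lemma}
\begin{proof}
a) We proceed by increasing order. If $M$ is a minimal normal subgroup of $E$, then $Q=E/M$ is already listed, and Theorem \ref{thm_cited}a) leaves $n^{O(dm)}$ possibilities for $Q$.

For abelian $M$, we find all irreducible actions of $Q$ on $M$ by trying at most $|\Aut(M)|^d\leq n^{dm}$ images of generators. For each action we run through $H^2(Q,M)$. Every resulting extension is generated by $d+1$ elements. Its class is determined by its isomorphism type, the embedding of $M$, and the projection onto $Q$. Hence $|H^2(Q,M)|\leq n^{c(d+1)m+2m}$.

If $M$ is nonabelian, then it is a direct power of a simple group. By the classification, the tables of all simple groups of order dividing $n$ are obtained in time $n^{O(1)}$ from their usual permutation or matrix generators. Since $Z(M)=1$, the group $E$ is the fibre product of $Q$ and $\Aut(M)$ over $\Out(M)$ with respect to one of at most $n^{dm}$ homomorphisms $Q\to\Out(M)$.

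After each order has been treated, we discard duplicates and the groups with $d(E)>d$.

b) Every $X\in\cX$ has $d(X)\leq\lambda(|X|)\leq2k$, so a) applies, and $|\cX|\leq t^{1+4ck^2}=p^{O(km)}$. A normal subgroup of index at most $t$ is the kernel of one of at most $t^m|\cX|$ homomorphisms into members of $\cX$.
\end{proof}

\section{Derived subgroups and few generators: Theorem C}\label{sec_struct}

\noindent We choose $B$ so that its derived subgroup cannot be made much smaller by passing to a characteristic subgroup of small index. We first study what this condition means for the commutator map.

\subsection{Alternating maps}
Let $\beta\colon V\times V\to W$ be an alternating bilinear map of finite $\GF(q)$-spaces with $\beta(V,V)=W$. We identify $\omega\in W^*$ with the alternating form $\omega\circ\beta$, which is nonzero if $\omega\ne0$. For $U\leq V$, let $\Ann(U)$ be the space of those $\omega\in W^*$ that vanish on $U\times U$, and let
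\[a(U)=\dim\Ann(U)=\dim W-\dim\beta(U,U).\]

\begin{proposition}\label{prop_alt}
Let $\Gamma$ be a group that acts linearly on $V$ and $W$ such that $\beta$ is equivariant. Suppose that $\dim W\leq k^2$ and that $a(U)\leq k\codim U$ for every $\Gamma$-invariant $U\leq V$. Then there is $S\leq V$ with $\dim S=O(k)$ and $\beta(S,S)=W$.
\end{proposition}
\begin{proof}
{\bf(1)} We show that
\begin{equation}\label{eq_stable}
a(U)\leq2k\codim U\qquad\text{for every }U\leq V.
\end{equation}
Write $j(U)=\codim U$. Let $U_1,U_2\leq V$, put $U_0=U_1\cap U_2$ and $U_3=U_1+U_2$, and let $r_i=\dim U_i/U_0$. A form in $\Ann(U_1)\cap\Ann(U_2)$ induces a pairing on $U_1/U_0\times U_2/U_0$, and it lies in $\Ann(U_3)$ if this pairing is zero. Since $\Ann(U_0)$ contains $\Ann(U_1)+\Ann(U_2)$, we obtain
\[a(U_0)+a(U_3)\geq a(U_1)+a(U_2)-r_1r_2.\]
Also $j(U_0)^2+j(U_3)^2=j(U_1)^2+j(U_2)^2+2r_1r_2$. Hence $f=a+j^2/2-2kj$ satisfies
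\begin{equation}\label{eq_super}
f(U_1\cap U_2)+f(U_1+U_2)\geq f(U_1)+f(U_2).
\end{equation}
Consider the subspaces with $j\leq2k$; on these we have $f\leq a-kj$. Suppose that the maximum of $f$ on them is positive. As $a\leq k^2$, every maximiser has $j<k$. The intersection of two maximisers therefore has $j\leq 2k$, and is a maximiser by \eqref{eq_super}. Thus there is a unique smallest maximiser $U$. It is $\Gamma$-invariant, so $f(U)\leq a(U)-kj(U)\leq0$, a contradiction. This proves \eqref{eq_stable} for $j(U)\leq2k$. For $j(U)>2k$ it follows from $a(U)\leq k^2$.

\smallskip
{\bf(2)} We find $S_0,V_1\leq V$ with $\dim S_0=O(k)$, $\codim V_1=O(k)$, and $\beta(V_1,V_1)\leq\beta(S_0,S_0)$.

Choose $x_1,\ldots,x_{2k},y_1,\ldots,y_{2k}\in V$ independently and uniformly. Among the $4k^2$ vectors $\beta(x_i,y_j)$, those that lie outside the span of all the others are linearly independent, so there are at most $k^2$ of them. By symmetry, $\beta(x_{2k},y_{2k})$ lies in the span of the others with probability at least $3/4$. Fix the $x_i$ and $y_i$ with $i<2k$ so that the conditional probability is still at least $3/4$, and let $X$ and $Y$ be their respective spans. For at least $3/4$ of all pairs $(x,y)$ there are then $x_0\in X$ and $y_0\in Y$ with
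\[\beta(x,y)\in\beta(x,y_0)+\beta(x_0,y)+\beta(X,Y),\quad\text{that is,}\quad\beta(x-x_0,y-y_0)\in\beta(X,Y).\]
Let $\gamma$ be the reduction of $\beta$ modulo $\beta(X,Y)$. We have shown that $|X||Y|\leq q^{4k-2}$ translates of the zero set of $\gamma$ cover $3/4$ of $V\times V$, so this zero set has density at least $q^{-4k}$. Lemma \ref{lem_slice} gives $V_1$ with $\codim V_1=O(k)$ and $\dim\gamma(V_1,V_1)=O(k)$. Let $S_0$ be spanned by $X$, $Y$, and $O(k)$ pairs of vectors whose $\gamma$-values span $\gamma(V_1,V_1)$.

\smallskip
{\bf(3)} We construct $S$. Write $V=T\oplus V_1$ and enlarge $S_0$ so that it contains $T$. A nonzero $\omega\in\Ann(S_0)$ vanishes on $T\times T$ and on $V_1\times V_1$, so its restriction to $T\times V_1$ has rank $i\geq1$. Then $T_\omega=\{x\in T:\omega(x,V_1)=0\}$ has codimension $i$ in $T$, and $\omega\in\Ann(T_\omega\oplus V_1)$. There are at most $q^{i\dim T}$ subspaces of codimension $i$ in $T$. By \eqref{eq_stable}, at most $q^{i(\dim T+2k)}$ forms $\omega$ have a given value of $i$.

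Let $S$ be spanned by $S_0$ and by $\dim T+2k+2$ independent uniform vectors $v\in V_1$. Each of these satisfies $\omega(T,v)=0$ with probability $q^{-i}$. The expected number of nonzero forms in $\Ann(S)$ is thus at most $\sum_{i\geq1}q^{-2i}<1$. Hence $\Ann(S)=0$ for some choice of $S$.
\end{proof}

\subsection{The structure theorem}
In a group that is not nilpotent, a second obstruction to Theorem C is a noncentral chief factor of high multiplicity, as in the split extension of $C_3^r$ by an inverting involution. To control it, let $\Psi(B)$ be the product of the orders of the noncentral abelian factors in a chief series of $B$.

\begin{lemma}\label{lem_psi}
If $B_1\unlhd B$, then $\Psi(B)/\Psi(B_1)$ is at least the product of the orders of those noncentral abelian factors in a chief series of $B$ that are centralised by $B_1$.
\end{lemma}
\begin{proof}
Take a chief series of $B$ through $B_1$ and refine its lower part to a chief series of $B_1$. Noncentral abelian factors of the latter come only from abelian chief factors of $B$ that are not centralised by $B_1$.
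\end{proof}

The next result is Theorem C. The extremal choice of $B$ is in the spirit of Chermak-Delgado \cite{CD}, and step (6) follows the count of maximal subgroups in \cite{Lub2}.

\begin{theorem}\label{thm_struct}
Every group $G$ of order $n$ has a characteristic subgroup $B$ with $|G:B|\leq t$ and a subgroup $H\leq B$ with $d(H)=O(k)$ and $H'=B'$.
\end{theorem}
\begin{proof}
Choose a characteristic subgroup $B$ of $G$ that minimises $|B'|\,\Psi(B)\,|G:B|^k$. Comparison with $G$ gives $|G:B|^k\leq n^2\leq t^k$, so $|G:B|\leq t$. Let $B_1\leq B$ be characteristic in $G$. Minimality bounds the product of $|B':B_1'|$ and $\Psi(B)/\Psi(B_1)$ by $|B:B_1|^k$. Both factors are at least $1$, so
\begin{equation}\label{eq_min}
|B':B_1'|\leq|B:B_1|^k\qquad\text{and}\qquad\Psi(B)/\Psi(B_1)\leq|B:B_1|^k.
\end{equation}

{\bf(1)} We show that every nontrivial irreducible $\GF(q)B$-module $M$ satisfies
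\begin{equation}\label{eq_mult}
|\End_B(M)|^{\delta_B(M)}\leq|M|^k.
\end{equation}
Let $r$ be the dimension of $M$ over the field $\End_B(M)$, so that $|B:C_B(M)|\leq|M|^r$. Suppose that $M$ has $u$ non-isomorphic conjugates under $\Aut(G)$. Each has multiplicity $\delta=\delta_B(M)$ in a chief series of $B$. The intersection $B_1$ of their centralisers in $B$ is characteristic in $G$, and $|B:B_1|\leq|M|^{ur}$. Lemma \ref{lem_psi} and \eqref{eq_min} give $|M|^{u\delta}\leq|M|^{urk}$. Thus $\delta\leq rk$, which is \eqref{eq_mult}.

\smallskip
{\bf(2)} We choose a first set of generators. For each prime $q\mid n$ let
\[V_q=B/B'B^q\qquad\text{and}\qquad W_q=B'/[B',B](B')^q.\]
Commutation induces an $\Aut(G)$-equivariant alternating map $\beta\colon V_q\times V_q\to W_q$ whose values span $W_q$, and $\dim W_q\leq m\leq k^2$. If $U\leq V_q$ is invariant, then its preimage $B_1$ in $B$ is characteristic in $G$, and $B_1'$ maps onto $\beta(U,U)$. By \eqref{eq_min} we have $q^{a(U)}\leq|B':B_1'|\leq q^{k\codim U}$, so Proposition \ref{prop_alt} applies. Since $B$ maps onto $\prod_qV_q$, there is a single set $S_1\subseteq B$ of size $O(k)$ whose commutators span $W_q$ for every $q$.

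\smallskip
{\bf(3)} We define $H$. Fix a chief series of $B$ through $B'$, with abelian factors $M_1,\ldots,M_h$. For $i,j\leq h$ let $X_{ij}$ be the group that $B$ induces on $M_i\oplus M_j$, and let $A_{ijq}=X_{ij}/X_{ij}'X_{ij}^q$ for $q\mid n$. In each case fix a quotient space of $A_{ijq}$ of dimension $\min(2k,\dim A_{ijq})$. The images of $8k$ independent uniform elements of $B$ fail to span this quotient with probability at most $q^{2k-8k}\leq2^{-6k}$. There are at most $m^3<2^{6k}$ triples $(i,j,q)$, so some set $S_2$ of at most $8k$ elements spans all these quotients. Let
\[H=\langle S_1,S_2\rangle B'\unlhd B.\]
This subgroup has the following property.
\begin{itemize}
\item[$(\ast)$] If the image of $H$ in $X_{ij}$ can be generated by fewer than $2k$ elements, then it is $X_{ij}$.
\end{itemize}
Indeed, in that case every $A_{ijq}$ has dimension less than $2k$ and is therefore spanned by $S_2$. So $H$ maps onto $X_{ij}/X_{ij}'$, and $B'\leq H$ maps onto $X_{ij}'$.

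\smallskip
{\bf(4)} We show that $H'=B'$. Otherwise, as $H'\unlhd B$, there is a chief factor $B'/K$ of $B$ with $H'\leq K$. Since $B'\leq H$, this factor is abelian and centralised by $H$. It is $B$-isomorphic to some $M_i$, so $(\ast)$ with $i=j$ shows that $B$ centralises it. Hence it has prime order $q$ and is a quotient of $W_q$. This contradicts (2), because the commutators of the elements of $S_1$ lie in $K$.

\smallskip
{\bf(5)} We show that every nontrivial irreducible $\GF(q)H$-module $M$ satisfies
\begin{equation}\label{eq_multH}
|\End_H(M)|^{\delta_H(M)}\leq|M|^k.
\end{equation}
This is clear if $\delta_H(M)\leq k$, so let $\delta_H(M)>k$. Let $L$ be the direct sum of the non-isomorphic $B$-conjugates of $M$. These all have the same multiplicity in a chief series of $H$. Thus $\delta_H(M)\dim L\leq m$, and so $\dim L<k$.

As $H/B'$ is abelian, every chief factor of $H$ isomorphic to $M$ occurs within some $M_i$ below $B'$. Let $M_i$ and $M_j$, not necessarily distinct, both have $M$ as an $H$-constituent. By Clifford's Theorem, $H$ acts on $M_i\oplus M_j$ with the same kernel as on $L$. By Theorem \ref{thm_cited}b), the image of $H$ in $X_{ij}$ is then generated by at most $\frac32\dim L<2k$ elements, so it is $X_{ij}$ by $(\ast)$. Consequently, $M_i$ and $M_j$ are $H$-irreducible, hence both $H$-isomorphic to $M$, and every $H$-homomorphism between them is a $B$-homomorphism. Thus $\delta_H(M)\leq\delta_B(M_i)$ and $\End_H(M)\cong\End_B(M_i)$, and \eqref{eq_multH} follows from \eqref{eq_mult}.

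\smallskip
{\bf(6)} We show that $d(H)=O(k)$. Let $U$ be a non-normal maximal subgroup of $H$ of index $i$, with core $K$. We count the possibilities for $K$.

Suppose that the primitive group $H/K$ has an abelian minimal normal subgroup $M=C/K$. Then $|M|=i$ and $C=C_H(M)$, and $M$ is a nontrivial module because $U$ is not normal. There are at most $m$ isomorphism types for $M$, and $K$ is the kernel of an $H$-equivariant homomorphism $C_H(M)\to M$. Induction along a chief series of $H$ shows that there are at most $|\End_H(M)|^{\delta_H(M)}$ such homomorphisms. By \eqref{eq_multH}, this leaves at most $mi^k$ possibilities for $K$.

Otherwise $H/K$ has at most two minimal normal subgroups, both nonabelian, and $K$ is the intersection of their centralisers in $H$. By the Jordan-H\"older Theorem, each of these is the centraliser of a factor in a fixed chief series of $H$. This leaves at most $m^2$ possibilities.

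By Theorem \ref{thm_cited}c), the group $H$ has at most $(mi^k+m^2)i^c\leq i^{5k+c}$ non-normal maximal subgroups of index $i$. So $5k+c+2$ independent uniform elements of $H$ lie in a common non-normal maximal subgroup with probability at most $\sum_{i\geq2}i^{-2}<1$. Choose a set $S_3$ of at most this size that lies in none. By (4), the set $S_1\cup S_2$ generates $H$ modulo $H'$, so it lies in no normal maximal subgroup. Hence $H=\langle S_1,S_2,S_3\rangle$.
\end{proof}

\begin{remark}\label{rem_sharp}
Let $P_s$ be the largest $s$-generator $p$-group whose Frattini subgroup is central and elementary abelian. It has order $p^{s(s+3)/2}$, and $P_s'$ is the exterior square of $P_s/\Phi(P_s)$, see \cite{Hig1}. A subgroup $B$ of index $p^j$ with $j\leq s$ satisfies $\log_p|B'|\geq\binom{s-j}{2}$, whereas every $H\leq P_s$ satisfies $\log_p|H'|\leq\binom{d(H)}{2}$. So $H'=B'$ forces $j+d(H)\geq s-1$. Thus $\log_p|G:B|$ and $d(H)$ in Theorem C cannot both be $o(\sqrt m)$.
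\end{remark}

\section{The number of frames: Theorem B}\label{sec_frames}

\noindent An \emph{isomorphism} of frames $(Q,N,\chi)\to(\tilde Q,\tilde N,\tilde\chi)$ is a pair of isomorphisms $Q\to\tilde Q$ and $N\to\tilde N$ that carries $\chi$ to $\tilde\chi$. We now single out one frame for each group.

\begin{definition}\label{def_D}
For a group $G$ let
\[D(G)=\bigcap\{B' : B\unlhd G\text{ and }|G:B|\leq t\}.\]
We call $G$ \emph{reduced} if $D(G)=1$. The \emph{canonical frame} of $G$ is $(G/D(G),D(G),\chi)$, where $\chi$ is induced by conjugation. Here $t$ is always the fixed number of Notation \ref{not_setup}, whatever the order of $G$.
\end{definition}

\begin{lemma}\label{lem_D}
The subgroup $D(G)$ is characteristic in $G$, and $G/D(G)$ is reduced. If $K\unlhd G$ and $G/K$ is reduced, then $D(G)\leq K$.
\end{lemma}
\begin{proof}
The first claim is clear. Each $B$ in Definition \ref{def_D} satisfies $D(G)\leq B'$, so $(B/D(G))'=B'/D(G)$, and these subgroups intersect trivially. If $B/K\unlhd G/K$ has index at most $t$, then $D(G)K/K\leq B'K/K=(B/K)'$. Hence $D(G)K/K\leq D(G/K)$.
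\end{proof}

\subsection{Reduction 1: the quotient}
Let $\cR(n)$ be a set of representatives of the reduced groups of order dividing $n$.

\begin{proposition}\label{prop_reduced}
The set $\cR(n)$ has moderate size and can be computed in moderate time.
\end{proposition}
\begin{proof}
Call $E$ a \emph{successor} of $Q$ if $E$ has a minimal normal subgroup $M$ and a normal subgroup $B$ such that
\[E/M\cong Q,\qquad|E:B|\leq t,\qquad M\cap B'=1.\]

{\bf(1)} Every reduced group $G$ is reached from the trivial group by a chain of successors. To see this, let $G_0=G$ and suppose that $1\ne G_i\unlhd G$ has been defined. Since $D(G)=1$, there is $B\unlhd G$ of index at most $t$ with $G_i\not\leq B'$. Choose a chief factor $G_i/G_{i+1}$ of $G$ with $G_i\cap B'\leq G_{i+1}$. Then $G_i\cap B'G_{i+1}=G_{i+1}$, so the image of $B$ shows that $G/G_{i+1}$ is a successor of $G/G_i$.

\smallskip
{\bf(2)} Let $Q$ and $y>1$ be given, with $y|Q|$ dividing $n$. We construct, in moderate time, a list of $y^{O(km)}$ groups of order $y|Q|$ that contains all successors of $Q$ of this order. Note that $y\geq p$. Let $E$, $M$, and $B$ be as above. By minimality, $M\cap B=1$ or $M\leq B$.

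{\bf(2.1)} If $M\cap B=1$, then $E$ is isomorphic to a subgroup of $Q\times X$ that projects onto $Q$, where $X\in\cX$ is isomorphic to $E/B$. Fix generators $g_1,\ldots,g_m$ of $Q$. Such a subgroup is generated by elements $(g_i,x_i)$ and $(1,x_i')$ with $1\leq i\leq m$. By Lemma \ref{lem_list}b), there are at most $t^{2m}|\cX|=p^{O(km)}$ choices. We try them all and keep the groups of order $y|Q|$.

{\bf(2.2)} If $M\leq B$, then $[M,B]\leq M\cap B'=1$. Put $C=B/M$ and $X=Q/C$. Then $M$ is an irreducible $\GF(q)X$-module, where $y$ is a power of $q$. There are $p^{O(km)}$ choices for $C$ by Lemma \ref{lem_list}b). For each of them there are at most $|X|\leq t$ isomorphism types for $M$; as $d(X)\leq2k$, they are found by trying at most $n^{2km}$ tuples of matrices.

Since $M\cap B'=1$, the central extension $B$ of $C$ by $M$ is inflated from the abelian extension $B/B'$ of $C/C'$ by $M$. So the class of $E$ lies in the subgroup $J\leq H^2(Q,M)$ of those classes whose restriction to $C$ lies in the image of $\Ext^1_{\mathbb Z}(C/C',M)\to H^2(C,M)$. The Lyndon-Hochschild-Serre spectral sequence bounds the kernel of this restriction and gives
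\[|J|\leq|\Ext^1_{\mathbb Z}(C/C',M)|\cdot|H^1(X,\Hom(C,M))|\cdot|H^2(X,M)|.\]
The first factor is at most $y^m$, and the second is at most $|\Hom(C,M)|^{d(X)}\leq y^{2km}$. The group $H^2(X,M)$ embeds in $H^2(X_q,M)$ for a Sylow $q$-subgroup $X_q$ of $X$. As $\lambda(|X_q|)\leq2k$, a power-commutator presentation of $X_q$ has at most $3k^2$ relators. An extension class is determined by the values in $M$ of these relators on lifts of the generators, so the third factor is at most $y^{3k^2}$. Hence $|J|\leq y^{O(km)}$. We compute $J$ by linear algebra and form the extension for each of its elements.

\smallskip
{\bf(3)} Starting with the trivial group, apply (2) repeatedly. There are at most $n^m$ sequences $(y_1,\ldots,y_r)$ of integers greater than $1$ whose product divides $n$, and each leads to at most $\prod_iy_i^{O(km)}\leq n^{O(km)}$ groups. By (1), every reduced group of order dividing $n$ occurs. It remains to discard duplicates and the groups that are not reduced.
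\end{proof}

\subsection{Reduction 2: the normal subgroup and the action}
The next result gives the upper bound in Theorem B.

\begin{proposition}\label{prop_frames}
One can compute in moderate time a set $\cF(n)$ of pairwise non-isomorphic frames $(Q,N,\chi)$, each with $Q$ reduced and $|Q||N|=n$, that contains a copy of the canonical frame of every group of order $n$. In particular, $|\cF(n)|$ is moderate.
\end{proposition}
\begin{proof}
Let $G$ have order $n$ and canonical frame $(Q,N,\chi)$, and let $B$ and $H$ be as in Theorem \ref{thm_struct}. Then
\[N=D(G)\leq B'=H'\leq H\unlhd B.\]
The group $G$ is generated by $m$ elements of $B$ and $2k$ further elements. So the subgroup $A\leq\Aut(N)$ induced by $G$ is generated by the restrictions of $m$ automorphisms of $H$ that preserve $N$, together with $2k$ automorphisms of $N$. The frame is therefore obtained by the following choices.
\begin{itemize}
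\item The group $H$: there are $n^{O(km)}$ choices by Lemma \ref{lem_list}a), since $d(H)=O(k)$.
\item The subgroup $N\leq H$: at most $n^m$ choices.
\item The $m$ automorphisms of $H$: at most $n^{md(H)}=n^{O(km)}$ choices.
\item The $2k$ automorphisms of $N$: at most $n^{2km}$ choices.
\item The group $Q\in\cR(n)$ of order $n/|N|$: a moderate number, by Proposition \ref{prop_reduced}.
\item The homomorphism $\chi\colon Q\to A/\Inn(N)$: at most $n^m$ choices, since $|A|\leq n$.
\end{itemize}
We run through all these choices. We abandon a choice if the automorphisms of $H$ do not preserve $N$, or if the group $A$ has more than $n$ elements or does not contain $\Inn(N)$. Finally, we remove isomorphic copies.
\end{proof}

The set $\cF(n)$ may contain frames that are not canonical for any group; they will contribute $0$ to the formula.

\subsection{The lower bound}
The following result completes the proof of Theorem B. It applies to every way of choosing a normal subgroup in each group.

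\begin{proposition}\label{prop_lower}
If every group of order $p^m$ arises from a frame in a set $\cF$, then $|\cF|\geq p^{m^{5/2}/72-O(m^2)}$.
\end{proposition}
\begin{proof}
We may assume that $m$ is large. Let $r=\lfloor m/6\rfloor$ and $s=\lfloor\sqrt m/2\rfloor$, and let $P=P_s=\langle x_1,\ldots,x_s\rangle$ be as in Remark \ref{rem_sharp}; then $|P|\leq p^{m/2}$. Let $M=V_0\oplus V_1\oplus V_2\oplus V_3$ be a $\GF(p)$-space with $\dim V_1=\dim V_2=\dim V_3=r$ and $|P||M|=p^m$. Let $\mathcal L$ be the space of endomorphisms $a$ of $M$ with
\[aV_1\leq V_2,\qquad aV_2\leq V_3,\qquad a(V_0\oplus V_3)=0;\]
it has dimension $2r^2$. Any product of three elements of $\mathcal L$ is zero, so the elements $1+a$ generate a $p$-group with central elementary abelian Frattini subgroup. Hence every $\mathbf a=(a_1,\ldots,a_s)\in\mathcal L^s$ defines a group $G(\mathbf a)=P\ltimes M$ of order $p^m$ in which $x_i$ acts as $1+a_i$.

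Fix a frame $(Q,N,\chi)$. For each $\mathbf a$ such that $G(\mathbf a)$ arises from it, choose corresponding maps $\iota\colon N\to G(\mathbf a)$ and $\pi\colon G(\mathbf a)\to Q$. Record the homomorphism $\pi|_M$, whose kernel we call $K$, the homomorphism $\iota^{-1}|_K\colon K\to N$, the elements $\pi(x_i)$, and the automorphisms of $N$ induced by the $x_i$. The latter are lifts of $\chi(\pi(x_i))$, so each has at most $|N|$ possible values. Thus there are at most $p^{2m^2+2ms}\leq p^{4m^2}$ records.

The record determines the action of each $x_i$ on $M/K$ and on $K$. So if $\mathbf a$ and $\mathbf b$ have the same record, then $a_i-b_i$ maps $M$ into $K$ and vanishes on $K$. With $U=K\cap V_2$, it therefore maps $V_1$ into $U$ and vanishes on $U$. These conditions define a subspace of $\mathcal L$ of dimension
\[r\dim U+(r-\dim U)r=r^2.\]
Hence one frame accounts for at most $p^{sr^2+4m^2}$ of the $p^{2sr^2}$ tuples $\mathbf a$, and $|\cF|\geq p^{sr^2-4m^2}$.
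\end{proof}

\section{The counting formula: Theorems A and D}\label{sec_formula}

\noindent A single frame can carry a large proportion of all groups of order $n$, so its extensions must be counted without inspecting them. We first show that the conditions we need are linear.

\subsection{Extensions with a given frame}
Let $F=(Q,N,\chi)$ be a frame with $|Q||N|$ dividing $n$, and let $\cE(F)$ be the set of equivalence classes of extensions $1\to N\to E\to Q\to1$ that induce $\chi$. We recall the description of this set from \cite{EM}, see also \cite[Section IV.6]{Brown}. Fix lifts $\alpha_g\in\Aut(N)$ of $\chi(g)$ with $\alpha_1=1$; they make $Z=Z(N)$ a $Q$-module. A \emph{factor set} is a map $f\colon Q\times Q\to N$ with $f(1,g)=f(g,1)=1$ and
\begin{equation}\label{eq_factor}
\alpha_g\alpha_h=\inn(f(g,h))\,\alpha_{gh},\qquad f(g,h)f(gh,l)=\alpha_g(f(h,l))f(g,hl)
\end{equation}
for all $g,h,l\in Q$. It defines an extension $E_f$ on the set $N\times Q$ by
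\begin{equation}\label{eq_prod}
(a,g)(b,h)=(a\,\alpha_g(b)\,f(g,h),\,gh).
\end{equation}
Every class in $\cE(F)$ contains some $E_f$, and two factor sets give the same class if and only if they differ by a coboundary with values in $Z$.

Fix a normalised map $f_0$ that satisfies the first condition in \eqref{eq_factor}. The other such maps are $zf_0$, where $z$ lies in the group $C^2(Q,Z)$ of normalised $2$-cochains. The second condition is then an inhomogeneous linear system for $z$. We call a subset of an abelian group \emph{affine} if it is empty or a coset of a subgroup. In this way $\cE(F)$ becomes an affine subset of $C^2(Q,Z)/B^2(Q,Z)$; if it is nonempty, then it is a coset of $H^2(Q,Z)$. We store a coset by a representative and subgroup generators. The set $\cE(F)$, as well as intersections and cardinalities of affine subsets, can then be computed in time $n^{O(1)}$.

The group $\Aut(F)$ has order at most $n^{2m}$, and it acts on $\cE(F)$ by changing the maps $N\to E$ and $E\to Q$. We write $Y^\theta$ for the set of elements of $Y\subseteq\cE(F)$ that are fixed by $\theta\in\Aut(F)$. A normal subgroup $K$ of $N$ is \emph{invariant} if it is preserved by all $\alpha_g$. In that case $\chi$ induces a frame $F/K$ with groups $Q$ and $N/K$, and $E\mapsto E/K$ induces a map $\cE(F)\to\cE(F/K)$, written $e\mapsto e/K$.

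\begin{lemma}\label{lem_affine}
For $\theta\in\Aut(F)$, the set $\cE(F)^\theta$ is affine. For invariant $K$ and $\varepsilon\in\cE(F/K)$, the set $\{e\in\cE(F):e/K=\varepsilon\}$ is affine. Both can be computed in time $n^{O(1)}$.
\end{lemma}
\begin{proof}
Each of the maps $e\mapsto\theta e$ and $e\mapsto e/K$ is induced by an isomorphism $\sigma\colon Q\to\tilde Q$ and an epimorphism $\tau\colon N\to\tilde N$ onto the groups of a frame $\tilde F$. If $f$ is a factor set for $F$, then $f^*=\tau\circ f\circ(\sigma^{-1}\times\sigma^{-1})$ is a factor set of the image extension, relative to the lifts $\alpha_g^*$ induced on $\tilde N$. Choose $u\colon\tilde Q\to\tilde N$ with $u(1)=1$ such that the lifts fixed for $\tilde F$ are $\inn(u(g))\alpha_g^*$; this choice does not depend on $f$. Relative to these lifts, the image has the factor set
\[\tilde f(g,h)=u(g)\,\alpha_g^*(u(h))\,f^*(g,h)\,u(gh)^{-1}.\]
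Since $\tau(Z(N))\leq Z(\tilde N)$, multiplying $f$ by a cocycle $z$ multiplies $\tilde f$ by $\tau\circ z\circ(\sigma^{-1}\times\sigma^{-1})$. So, after the choice of a base point in $\cE(F)$, both maps are explicit homomorphisms followed by translations. Their fibres and fixed points are solution sets of linear systems of size $n^{O(1)}$.
\end{proof}

\subsection{Reduction 3: removing the non-canonical extensions}
From now on let $F=(Q,N,\chi)\in\cF(n)$. As $Q$ is reduced, Lemma \ref{lem_D} gives $D(E)\leq N$ for every extension $E$ with frame $F$. Let $\cE^*(F)\subseteq\cE(F)$ be the set of classes with $D(E)=N$.

\begin{lemma}\label{lem_orbits}
The isomorphism types of groups with canonical frame isomorphic to $F$ are in bijection with the $\Aut(F)$-orbits on $\cE^*(F)$.
\end{lemma}
\begin{proof}
These groups are exactly the middle terms of the extensions in $\cE^*(F)$, and $\Aut(F)$ does not change the middle term. Conversely, an isomorphism $E_1\to E_2$ of two such middle terms maps $D(E_1)=N$ onto $D(E_2)=N$. It thus induces an automorphism of $F$ that carries the first class to the second.
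\end{proof}

The set $\cE^*(F)$ is usually not affine. We express its indicator function as a short integer combination of indicator functions of affine sets.

\begin{definition}\label{def_P}
Let $\cP(F)$ be the set of pairs $x=(K,\varepsilon)$ where $K\unlhd N$ is invariant and $\varepsilon\in\cE(F/K)$ has a reduced middle term. Write $(K,\varepsilon)\preceq(K_1,\varepsilon_1)$ if $K_1\leq K$ and $\varepsilon_1$ maps to $\varepsilon$ under $\cE(F/K_1)\to\cE(F/K)$. This partial order has a least element $\hat0$, the unique pair with $K=N$. Define integers $\mu(x)$ by $\mu(\hat0)=1$ and $\sum_{y\preceq x}\mu(y)=0$ for $x\neq\hat0$, and put
\[\cE(F)_x=\{e\in\cE(F):e/K=\varepsilon\}.\]
\end{definition}

\begin{proposition}\label{prop_mobius}
The poset $\cP(F)$ has moderate size, and $\cP(F)$ and $\mu$ can be computed in moderate time. Every subset $Y\subseteq\cE(F)$ satisfies
\begin{equation}\label{eq_mobius}
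|Y\cap\cE^*(F)|=\sum\nolimits_{x\in\cP(F)}\mu(x)\,|Y\cap\cE(F)_x|.
\end{equation}
If $Y$ is affine, then this number can be computed in moderate time.
\end{proposition}
\begin{proof}
Every $(K,\varepsilon)\in\cP(F)$ is represented by a group $R\in\cR(n)$, a homomorphism $N\to R$ with kernel $K$, and a homomorphism $R\to Q$. There are at most $n^{2m}|\cR(n)|$ such triples, which is moderate by Proposition \ref{prop_reduced}. We keep those for which $K$ is invariant and $1\to N/K\to R\to Q\to1$ is an extension with frame $F/K$. Equality and the relation $\preceq$ are decided by comparing factor sets. The subgroups $K$ decrease strictly along a chain in $\cP(F)$, so chains have length at most $m$. Hence $|\mu(x)|\leq|\cP(F)|^m$, and the defining recursion computes $\mu$ in moderate time.

Let $e\in\cE(F)$ have middle term $E$. By Lemma \ref{lem_D}, the pair $x(e)=(D(E),e/D(E))$ lies in $\cP(F)$. We claim that, for $x=(K,\varepsilon)\in\cP(F)$,
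\[e\in\cE(F)_x\quad\Longleftrightarrow\quad x\preceq x(e).\]
If $e/K=\varepsilon$, then $E/K$ is reduced, so $D(E)\leq K$ by Lemma \ref{lem_D}, and $x\preceq x(e)$. The converse is immediate. Therefore the sum of $\mu(x)$ over all $x$ with $e\in\cE(F)_x$ is $1$ if $x(e)=\hat0$, and $0$ otherwise. Since $x(e)=\hat0$ means $e\in\cE^*(F)$, summing over $e\in Y$ gives \eqref{eq_mobius}. The last claim follows from Lemma \ref{lem_affine}.
\end{proof}

\subsection{The main formula}
We can now combine the three reductions.

\begin{proof}[Proof of Theorems A and D]
By Proposition \ref{prop_frames}, the canonical frame of a group of order $n$ is isomorphic to exactly one $F\in\cF(n)$. Lemma \ref{lem_orbits} and the Cauchy-Frobenius Lemma give
\begin{equation}\label{eq_CF}
\gnu(n)=\sum_{F\in\cF(n)}\frac1{|\Aut(F)|}\sum_{\theta\in\Aut(F)}|\cE^*(F)^\theta|.
\end{equation}
Applying \eqref{eq_mobius} with $Y=\cE(F)^\theta$ yields the formula in Theorem D. By Propositions \ref{prop_frames} and \ref{prop_mobius}, and since $|\Aut(F)|\leq n^{2m}$, the three index sets have moderate size and can be computed in moderate time, together with $\mu$. By Lemma \ref{lem_affine}, each $|\cE(F)_x^\theta|$ is computed in time $n^{O(1)}$. The total time is therefore $p^{O(m^{5/2})}$. This is $\exp(O((\log n)^{5/2}))$ because $m\log p\leq2\log n$ and $m=O(\log n)$.
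\end{proof}

\begin{example}
The value of $t$ matters only for the construction of $\cF(n)$ and the running time. The formula holds for every $t\geq1$, provided that $\cF(n)$ contains the canonical frames. We illustrate it with $n=8$ and $t=1$, so that $D(G)=G'$ and the reduced groups are the abelian ones.

The three frames with $N=1$ contribute $1$ each. The only other canonical frame is $F=(C_2^2,C_2,1)$. Here $\cE(F)$ is the space of the $8$ binary quadratic forms over $\GF(2)$, and $\Aut(F)=\GL_2(2)$. The poset $\cP(F)$ consists of $\hat0$ and the four abelian extensions, which are the squares of linear forms; each of these has $\mu=-1$. For $\theta$ of order $1$, $2$, and $3$, the innermost sum is $8-4$, $4-2$, and $2-1$, respectively. Thus $\gnu(8)=3+\frac16(4+3\cdot2+2\cdot1)=5$.
\end{example}

\begin{remark}
Proposition \ref{prop_lower} shows that a method which runs through a complete set of frames cannot improve the exponent $5/2$. It is not a lower bound for all algorithms, and we do not know whether $\gnu(p^m)$ can be computed in time $p^{O(m^2)}$.
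\end{remark}

\section{Applications: subclasses, random groups, and identification}\label{sec_app}

\noindent Dietrich-Jefferies \cite[Section 7]{DJ} explain how counting formulas support the construction and identification of groups in computer algebra systems. Equation \eqref{eq_mobius} gives results of this kind for all orders.

\begin{corollary}\label{cor_app}
Each of the following tasks can be carried out in time $p^{O(m^{5/2})}$.
\begin{itemize}
\item[\rm a)] Count the solvable groups of order $n$, the perfect ones, or those that satisfy a fixed law. In the last case the implied constant may depend on the law.
\item[\rm b)] Output a group whose isomorphism type is exactly uniformly distributed among the groups of order $n$. Here the bound refers to the expected time.
\item[\rm c)] Assign to a given group $G$ of order $n$ a positive integer $\mathrm{ID}(G)\leq n^{2m}\gnu(n)$, such that two groups have the same ID if and only if they are isomorphic; and construct a copy of $G$ from $n$ and $\mathrm{ID}(G)$.
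\end{itemize}
\end{corollary}
\begin{proof}
a) A group $G$ with canonical frame $(Q,N,\chi)$ is solvable if and only if $Q$ and $N$ are. Since $N\leq G'$, it is perfect if and only if $Q$ is. In these cases we restrict the outer sum in \eqref{eq_CF}.

For groups of order $n$, we may replace inverses by $(n-1)$-th powers and write a law in $r$ variables as $w=X_{i_1}\cdots X_{i_l}$. Let $f$ be a factor set and $z$ a cocycle with values in $Z(N)$. By \eqref{eq_prod}, the values of $w$ at $(a_1,g_1),\ldots,(a_r,g_r)$ in $E_{zf}$ and in $E_f$ differ by the factor
\[\prod\nolimits_{j=2}^lz(g_{i_1}\cdots g_{i_{j-1}},\,g_{i_j})\in Z(N).\]
So the law amounts to $n^r$ affine conditions on $z$. The classes that satisfy it form an affine $\Aut(F)$-invariant set $Y_w$, and we apply \eqref{eq_mobius} with $Y=Y_w^\theta$.

For b) and c), fix for each $F$ a composition series of $C^2(Q,Z(N))/B^2(Q,Z(N))$ and a generator for each factor. Order $\cE(F)$ lexicographically by the resulting exponent vectors. These have at most $mn^2$ entries, each less than $n$, and prescribing their initial entries defines an affine set. So for affine $Y$, we can determine the position of an element in $Y\cap\cE^*(F)$, or the element in a given position, by $n^{O(1)}$ applications of Proposition \ref{prop_mobius}.

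b) We use the method of Dixon-Wilf \cite{DW}. Choose $(F,\theta)$ with probability
\[\frac{|\cE^*(F)^\theta|}{|\Aut(F)|\gnu(n)},\]
which is possible by \eqref{eq_CF}. Then choose $e\in\cE^*(F)^\theta$ uniformly, by choosing its position, and output the middle term. A given $e\in\cE^*(F)$ with stabiliser $\Aut(F)_e$ occurs with probability $|\Aut(F)_e|/(|\Aut(F)|\gnu(n))$. Hence every orbit occurs with probability $1/\gnu(n)$.

c) Number the elements of the sets $\cE^*(F)$ consecutively, as $F$ runs through $\cF(n)$. Every $\Aut(F)$-orbit has at most $n^{2m}$ elements, so at most $n^{2m}\gnu(n)$ numbers are used. Given $G$, compute its canonical frame and all isomorphisms from it to a member $F$ of $\cF(n)$. These yield the orbit that corresponds to $G$ in Lemma \ref{lem_orbits}, and we let $\mathrm{ID}(G)$ be the least number in this orbit. The element with this number gives a factor set for a copy of $G$.
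\end{proof}

For $n=p^m$ with $m\to\infty$, the identifiers in c) have $(1+o(1))\log_2\gnu(n)$ bits by \eqref{eq_HS}, which is asymptotically optimal. Unlike those of the SmallGroups library \cite{BEO}, they are not consecutive. We leave open whether a numbering by $1,\ldots,\gnu(n)$ can be computed within the same time bound.

\end{document}
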